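\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,manfnt,enumitem}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}
\swapnumbers
\setenumerate[0]{label=(\alph*)}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{question}[subsubsection]{Question}

\newcommand{\FF}{\mathbf{F}}
\newcommand{\po}{\mathbf{P}^1}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Ascr}{\mathscr{A}}
\newcommand{\Escr}{\mathscr{E}}
\newcommand{\Fscr}{\mathscr{F}}
\newcommand{\Kscr}{\mathscr{K}}
\newcommand{\Lscr}{\mathscr{L}}
\newcommand{\Mscr}{\mathscr{M}}
\newcommand{\Nscr}{\mathscr{N}}
\newcommand{\Vscr}{\mathscr{V}}
\newcommand{\SEnd}{\mathscr{E}\!\mathit{nd}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
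\DeclareMathOperator{\Spec}{Spec}

\title{Class field towers in polynomial time and explicit codes over prime fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given an odd prime power $q$, we consider Galois $2$-covers of the projective line over $\FF_q$ which have a prescribed branch locus, ramification indices at most $2$ and a prescribed set of completely split rational points. Serre's class field towers are of this kind. They are infinite by the Golod-Shafarevich inequality, which does not supply equations. We prove that every infinite extension of this kind contains a tower whose curves can be computed deterministically, in time polynomial in the genus. The algorithm obtains each double cover from a rank one idempotent in the endomorphism algebra of a twisted equivariant vector bundle, and it computes no class group. As an application, for every prime $p>2^{3600}$ we obtain linear codes over $\FF_p$ which exceed the asymptotic Gilbert-Varshamov bound, are constructed in polynomial time and are decoded in polynomial time up to half their designed distance.
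\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper makes a family of class field towers effective (\S\ref{sec-intro-towers}) and uses them to construct linear codes over large prime fields which are better than random ones (\S\ref{sec-intro-codes}). Its main observation is that a Galois tower can be climbed one \textit{central} step at a time, and that a central step is a problem in linear algebra on the projective line.

\subsection{Codes beyond the Gilbert-Varshamov bound}
\label{sec-intro-GV}
Let $H_q$ be the $q$-ary entropy function. Long random linear codes over $\FF_q$ of relative distance $\delta$ have rate $1-H_q(\delta)$; this is the Gilbert-Varshamov (GV) bound. Tsfasman-Vl\u{a}du\c{t}-Zink \cite{TVZ} obtain rate $1-\delta-\gamma$ from a sequence of curves $Y$ over $\FF_q$ whose genera tend to infinity and satisfy $\limsup g(Y)/|Y(\FF_q)| \leq \gamma$. The function $H_q(\delta)-\delta$ attains its maximum $\log_q(2-1/q)$ at $\delta=(q-1)/(2q-1)$. So their rate exceeds the GV bound for some $\delta$ exactly when
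\begin{equation}
\label{eq-GV}
\gamma<\log_q(2-1/q). \tag{GV}
\end{equation}

\begin{question}
\label{q-main}
Are there prime fields over which linear codes exceed the asymptotic GV bound? If so, can such codes be constructed and decoded in time polynomial in their length?
\end{question}

The word `linear' matters: Nonlinear codes can be moved between alphabets of nearby sizes, and they are known to exceed the bound over all large alphabets \cite{ZL}, \cite{Liang}. Three sources of curves bear on~\ref{q-main}.

\subsubsection{Modular curves}
These satisfy~\eqref{eq-GV} for squares $q \geq 49$ \cite{Ihara}, \cite{TVZ}, and they give codes with a polynomial time construction \cite{KTV}.

\subsubsection{Recursive towers}
\label{sec-intro-recursive}
Garcia-Stichtenoth \cite{GS} reach the same ratio with explicit equations. The towers of Bassa-Beelen-Garcia-Stichtenoth \cite{BBGS15} satisfy~\eqref{eq-GV} for every non-prime $q \geq 49$ other than $125$ \cite{BBGS14}. Over $\FF_p$ with $p>3$, Bassa-Ritzenthaler \cite{BR} construct recursive towers with $\gamma=(p-2)/2$, which is far from~\eqref{eq-GV}. See \cite{Beelen} for a survey.

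\subsubsection{Class field towers}
\label{sec-intro-serre}
Serre \cite{Serre} shows that over every finite field one may take $1/\gamma=c\log_2 q$ for an absolute constant $c>0$, and Niederreiter-Xing \cite[Th.~5.2.9]{NX} give $c=1/96$. Two obstacles separate this from~\ref{q-main}. One is numerical, since~\eqref{eq-GV} requires $c>1$; see \cite{Liang}, and \cite{BBGM} for the same obstacle in the sum-rank metric. The other is algorithmic. The next curve in a class field tower is defined by the class group of the current one, which is exponentially large in the genus. We know of no earlier polynomial time construction of such a tower. The algorithmic obstacle is our main subject.

\subsection{Computing class field towers}
\label{sec-intro-towers}
Throughout, $q$ is odd and $k=\FF_q$.

\subsubsection{\texorpdfstring{$(B,S)$}{(B,S)}-covers}
\label{sec-def-cover}
Let $B$ be a reduced effective divisor of degree $n$ on $\po_k$, and let $S$ be a nonempty set of rational points outside $B$. A \underline{$(B,S)$-cover} is a Galois cover $\pi:Y \to \po_k$, with $Y$ smooth, projective and connected, such that:
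\begin{enumerate}
\item The Galois group is a $2$-group;
\item The map $\pi$ is \'etale outside $B$ and its ramification indices are at most $2$;
\item Every point of $S$ splits completely in $Y$.
\end{enumerate}
Let $\Omega(B,S)$ be the compositum of the function fields of all $(B,S)$-covers and let $\Gamma(B,S)$ be its Galois group over $k(\po)$. Set
$$\gamma(B,S):=\frac{n-4}{4|S|}.$$
Every $(B,S)$-cover satisfies $g(Y)-1 \leq \gamma(B,S)\,|\pi^{-1}(S)|$, see~\ref{lem-numerics}. For example, if $X$ is a $(B,S)$-cover of degree $2$, then $\Omega(B,S)$ contains the $2$-class field tower of $X$ in which the points above $S$ split. This is the setting of Serre's construction for odd $q$.

A \underline{model} of a cover is a decomposition of $\pi_*\Ocal_Y$ into line bundles on $\po_k$, together with the multiplication table and the matrices of the Galois action~(\ref{sec-models}).

\begin{theorem}
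\label{th-algorithm}
There is a deterministic algorithm which, given $q,B,S$ and a model of a $(B,S)$-cover $Y$ of degree $m$, does one of the following in time polynomial in $m$, $n$ and $q$:
\begin{enumerate}
\item It outputs a model of a $(B,S)$-cover of degree $2m$ which dominates $Y$;
\item It reports, correctly, that $k(Y)=\Omega(B,S)$.
\end{enumerate}
In particular, if $\Gamma(B,S)$ is infinite, then there is a tower $\cdots \to Y_2 \to Y_1 \to Y_0=\po_k$ of $(B,S)$-covers in which $Y_j$ has degree $2^j$ and is computed in time polynomial in $2^j$.
\end{theorem}

\subsection{Explicit codes over prime fields}
\label{sec-intro-codes}
A model carries enough information to write down algebraic geometry codes and to decode them.

\begin{theorem}
\label{th-codes}
Fix $q$, a pair $(B,S)$ with $\Gamma(B,S)$ infinite and a rational number $0<\delta<1$. Put $\gamma=\gamma(B,S)$. For every $j \geq 0$ there is a linear code over $\FF_q$ of length $\nu=2^j|S|$ with the following properties.
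\begin{enumerate}
\item \label{item-parameters} Its minimum distance is at least $\delta\nu$ and its dimension is at least $(1-\delta-\gamma)\nu-1$.
\item \label{item-construct} A generator matrix is computed deterministically in time polynomial in $\nu$.
\item \label{item-decode} If $\gamma \leq 1/5$, then a deterministic algorithm corrects every pattern of fewer than $\delta\nu/2$ errors in time polynomial in $\nu$.
\end{enumerate}
\end{theorem}

The published estimates~(\ref{sec-intro-serre}) are too weak to feed into~\ref{th-codes}, so we also prove the estimate that we need.

\begin{proposition}
\label{prop-pairs}
For all large odd $q$ there is a pair $(B,S)$ with $\Gamma(B,S)$ infinite and
$$\frac{1}{\gamma(B,S)} \geq \Big(\frac4e-o(1)\Big)\log_2 q \qquad (q \to \infty).$$
For every odd $q>2^{3600}$ there is a pair with $\Gamma(B,S)$ infinite for which $\gamma(B,S)$ satisfies~\eqref{eq-GV}.
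\end{proposition}

Combining~\ref{th-codes} with~\ref{prop-pairs} answers both parts of~\ref{q-main}:

\begin{corollary}
\label{cor-main}
Let $p>2^{3600}$ be a prime. There are $\delta \in (0,1-1/p)$, a rate $\rho>1-H_p(\delta)$ and an infinite family of linear codes over $\FF_p$, of rate at least $\rho$ and relative distance at least $\delta$, which are constructed in deterministic polynomial time and decoded in deterministic polynomial time from any fraction of errors less than $\delta/2$. For all sufficiently large $p$, one may take any rational $\delta \in [1/5,4/5]$.
\end{corollary}

\subsubsection{\texorpdfstring{\textdbend}{!} Limitations}
The bound on $p$ has not been optimized, and we say nothing about~\ref{q-main} for small primes. We do not improve the logarithmic order of Serre's bound. In~\ref{th-codes} and~\ref{cor-main} the field is fixed, and $(B,S)$ is a finite datum chosen once and for all. The algorithms are polynomial, but they are not meant to be practical.

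\subsection{The method and its antecedents}
The relation between central embedding problems and the splitting of crossed products goes back to Brauer and Witt \cite{Witt}. Ivanyos-Kutas-R\'onyai \cite{IKR} split a matrix algebra over $\FF_q(x)$ by finding a rank one idempotent in the finite algebra of elements which are integral at all places. We use the same principle in \S\ref{sec-twisted}, where the relevant maximal order can be written down directly. Two further points are needed to climb a tower. First, the number of central extensions to be tried is not polynomially bounded, so we linearize the search (\S\ref{sec-algorithm}). Second, a polynomial growth of the data at each of the $\log_2 m$ steps would be fatal. This is prevented by~\ref{lem-numerics}, which bounds the degrees in a model independently of $m$.

The proof of~\ref{prop-pairs} in \S\ref{sec-GS} combines the pigeonhole principle with the technique of Hajir-Maire-Ramakrishna \cite{HMR} of cutting a tower by Frobenius elements which lie deep in the Zassenhaus filtration. The decoder of \S\ref{sec-codes} is a version of Ehrhard's \cite{Ehrhard}.

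\section{Notation \texorpdfstring{\&}{and} Background}

\subsection{Covers}
By Abhyankar's lemma, the conditions~\ref{sec-def-cover} are stable under composita. They also pass to Galois subcovers. Hence the function fields of the $(B,S)$-covers are precisely the finite Galois subextensions of $\Omega(B,S)$. Since $S \neq \emptyset$, a $(B,S)$-cover has a rational point, so it is geometrically connected. Fix $s_0 \in S$. For every closed point $b$ of $\po_k$, fix a binary form $h_b$ with divisor $b$.

\begin{lemma}
\label{lem-numerics}
Let $\pi:Y \to \po_k$ be a $(B,S)$-cover of degree $m$. Then $\pi^{-1}(S)$ consists of $m|S|$ rational points, $g(Y)-1 \leq m(n-4)/4$ and
$$\pi_*\Ocal_Y \cong \bigoplus_{i=1}^m\Ocal(-d_i) \quad \textnormal{ with } \quad 0 \leq d_i \leq n.$$
\end{lemma}

\subsubsection{Proof}
The ramification divisor $R$ satisfies $2R \leq \pi^*B$, which gives the bound on the genus. The bundle $\pi_*\Ocal_Y$ splits by Grothendieck's theorem. One has $H^0(Y,\pi^*\Ocal(-1))=0$, so $d_i \geq 0$. By duality, $(\pi_*\Ocal_Y)^{\vee}=\pi_*\Ocal_Y(R) \subset (\pi_*\Ocal_Y)(B)$. Hence $(\pi_*\Ocal_Y)^{\vee}(-n-1)$ has no nonzero section, and $d_i \leq n$. \qed

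\subsection{Linear algebra on the projective line}

\subsubsection{Split bundles and models}
\label{sec-models}
A \underline{split bundle} is a bundle given as $\bigoplus_i\Ocal(a_i)$. Its \underline{size} is its rank plus $\max_i|a_i|$. A homomorphism of split bundles is a matrix of binary forms, so the space of all homomorphisms has dimension polynomial in the sizes. The homomorphisms which intertwine given endomorphisms are therefore found by solving a linear system of polynomial size over $k$.

A model of $Y$ consists of a splitting of $\pi_*\Ocal_Y$, the multiplication $\pi_*\Ocal_Y \otimes \pi_*\Ocal_Y \to \pi_*\Ocal_Y$ and the $m$ automorphisms given by the Galois group. By~\ref{lem-numerics}, all the forms involved have degree at most $2n$. So \textit{every} model consists of $O(m^3(n+1))$ elements of $k$. A vector bundle $\Fscr$ on $Y$ is described by a splitting of $\pi_*\Fscr$ and the action of $\pi_*\Ocal_Y$ on it. Its degree is $\deg\pi_*\Fscr-\operatorname{rk}(\Fscr)\deg\pi_*\Ocal_Y$.

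\subsubsection{Splitting a subsheaf}
\label{sec-subsheaf}
Let $\Fscr$ be a split bundle of size $\sigma$. Let $\Kscr \subset \Fscr$ be a subsheaf which either is a direct summand or contains $\Fscr(-B)$. The degrees of the line bundle summands of $\Kscr$ then lie in $[-\sigma-n,\sigma]$. Suppose that the subspaces $H^0(\Kscr(j)) \subset H^0(\Fscr(j))$ are known for $|j| \leq \sigma+n$. For each such $j$, choose a basis of a complement to $H^0(\Ocal(1)) \cdot H^0(\Kscr(j-1))$ in $H^0(\Kscr(j))$. The graded module $\bigoplus_jH^0(\Kscr(j))$ is free and the chosen elements form a basis of it. So this splits $\Kscr$ in polynomial time. Maps which preserve $\Kscr$ are rewritten in the new basis by solving linear equations.

\subsubsection{Fibers}
\label{sec-fibers}
Let $\Lambda$ be a commutative $k$-algebra of finite dimension $d$, given by its multiplication table. Its nilradical is the kernel of the $d$th power of the linear map $a \mapsto a^q$. The fixed space of that map is spanned by the primitive idempotents of $\Lambda$. As in Berlekamp's algorithm \cite{Berlekamp}, they are found by simultaneous diagonalization, trying all $q$ eigenvalues.

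Apply this to the restriction of $\pi_*\Ocal_Y$ to $B$, and to the subschemes $h_s^J=0$ for $s \in S$. In time polynomial in $m,n,q,J$ one obtains the closed points of $Y$ above $B \cup S$, the maps to their residue fields, the Galois action on them, their inertia groups, and the expansions of sections to order $J$ at the points above $S$.

\subsection{Pro-\texorpdfstring{$2$}{2} groups}

\subsubsection{The Zassenhaus filtration}
\label{sec-zassenhaus}
For a finitely generated pro-$2$ group $\Gamma$, let $D_i\Gamma$ be the subgroup of elements congruent to $1$ modulo the $i$th power of the augmentation ideal of $\FF_2[[\Gamma]]$. Then $D_2\Gamma$ is the Frattini subgroup, and a surjection $\Gamma \to \Gamma'$ maps $D_i\Gamma$ onto $D_i\Gamma'$. For the free pro-$2$ group $F_n$ of rank $n$, the associated graded is the free restricted Lie algebra on $n$ generators \cite[Appendix]{Lazard}. So
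$$\dim_{\FF_2} D_iF_n/D_{i+1}F_n=\sum_{2^j \mid i}w_n(i/2^j), \qquad w_n(i)=\frac1i\sum_{d \mid i}\mu(d)n^{i/d}.$$
Put $e_l(n):=\log_2|F_n/D_lF_n|$. Then $e_3(n)=n(n+3)/2$, and $e_l(n) \sim n^{l-1}/(l-1)$ for fixed $l \geq 3$ as $n \to \infty$.

\begin{theorem}[Golod-Shafarevich, Vinberg {\cite{Vinberg}, see \cite[\S1]{HMR}}]
\label{th-vinberg}
Let $\Gamma$ be the quotient of $F_r$ by the closed normal subgroup generated by finitely many elements $\rho_i \in D_{l_i}F_r$, where $l_i \geq 2$. If $1-rt+\sum_it^{l_i} \leq 0$ for some $t \in (0,1)$, then $\Gamma$ is infinite.
\end{theorem}

\section{Class field towers I: Twisted line bundles}
\label{sec-twisted}
In \S\S\ref{sec-twisted}-\ref{sec-algorithm}, let $\pi:Y \to \po_k$ be a $(B,S)$-cover of degree $m$ with group $G$, given by a model. `Polynomial' means polynomial in $m,n,q$. Let $R$ be the set of closed points of $Y$ at which $\pi$ ramifies. For $y \in R$, let $\tau_y \in G$ be the generator of the inertia group. For $s \in S$, fix a point $P_s \in Y(k)$ above $s$.

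\subsection{Marked cocycles}

\subsubsection{Definition}
\label{sec-marked}
A normalized $2$-cocycle $c:G \times G \to \{\pm1\}$ defines a group $G_c=\{\pm1\} \times G$ with product $(\alpha,g)(\alpha',g')=(\alpha\alpha' c(g,g'),gg')$. Put $z=(-1,1)$. A \underline{marked cocycle} is a pair $\xi=(c,\epsilon)$, where $\epsilon:R \to \{\pm1\}$, such that the lifts $\tilde\tau_y:=(\epsilon(y),\tau_y)$ satisfy
$$\tilde\tau_y^2=1 \quad \textnormal{ and } \quad \tilde g\,\tilde\tau_y\,\tilde g^{-1}=\tilde\tau_{gy} \quad \textnormal{ for all } y \in R \textnormal{ and } \tilde g=(\alpha,g) \in G_c.$$
Explicitly, the conditions are $c(\tau_y,\tau_y)=1$ and $\epsilon(y)c(g,\tau_y)=\epsilon(gy)c(\tau_{gy},g)$. Together with the cocycle identity, they are polynomially many linear equations over $\FF_2$. So the marked cocycles form an $\FF_2$-vector space $Z$, written multiplicatively, and a basis of $Z$ is computed in polynomial time.

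\subsubsection{\texorpdfstring{$\xi$}{xi}-bundles}
A \underline{$\xi$-bundle} is a vector bundle on $Y$ with an action of $G_c$ lifting the action of $G$ on $Y$, such that $z$ acts by $-1$ and $\tilde\tau_y$ acts trivially on the fiber at $y$ for all $y \in R$. The tensor product of a $\xi$-bundle and a $\xi'$-bundle is a $\xi\xi'$-bundle. The dual of a $\xi$-bundle is a $\xi$-bundle. For the trivial element $1 \in Z$, a $1$-bundle is a $G$-equivariant bundle on whose fibers the inertia groups act trivially.

\begin{lemma}
\label{lem-descent}
If $\Fscr$ is a $1$-bundle, then the natural map $\pi^*(\pi_*\Fscr)^G \to \Fscr$ is an isomorphism.
\end{lemma}

\subsubsection{Proof}
Pass to the strict henselization of $\po_k$ at a closed point. There $Y$ is a disjoint union of local schemes, permuted transitively by $G$, and the stabilizer of one of them is its inertia group. This group has order invertible in $k$ and acts trivially on the closed fiber of $\Fscr$. Averaging a basis of $\Fscr$ therefore gives an invariant basis. \qed

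\subsection{Finding a \texorpdfstring{$\xi$}{xi}-line bundle}

\begin{proposition}
\label{prop-line}
For every $\xi \in Z$ there is a $\xi$-line bundle $\Lscr$. It is unique up to isomorphism and tensoring with $\pi^*\Ocal(j)$, $j \in \mathbf{Z}$. Such an $\Lscr$, with its $G_c$-action, is computed in polynomial time.
\end{proposition}

Uniqueness follows from~\ref{lem-descent}, applied to the ratio of two $\xi$-line bundles. The construction occupies~\ref{sec-rank-m}-\ref{sec-proof-line}.

\subsubsection{A \texorpdfstring{$\xi$}{xi}-bundle of rank \texorpdfstring{$m$}{m}}
\label{sec-rank-m}
Let $W=k[G_c]/(1+z)$. It is a representation of $G_c$ of dimension $m$ on which $z$ acts by $-1$. Give $\Ocal_Y \otimes W$ the diagonal action and define
$$\Escr:=\ker\Big(\Ocal_Y \otimes W \longrightarrow \bigoplus_{y \in R}k(y) \otimes W,\quad u \longmapsto \big((1-\tilde\tau_y)u(y)\big)_y\Big).$$
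The conjugation rule in~\ref{sec-marked} shows that $\Escr$ is stable under $G_c$. If $W_{\pm}$ are the eigenspaces of $\tilde\tau_y$ and $\mathfrak m_y$ is the maximal ideal at $y$, then
$$\Escr_y=(\Ocal_{Y,y} \otimes W_+) \oplus (\mathfrak m_y \otimes W_-).$$
Since $\tau_y$ acts by $-1$ on $\mathfrak m_y/\mathfrak m_y^2$, the element $\tilde\tau_y$ acts trivially on the fiber of $\Escr$ at $y$. Thus $\Escr$ is a $\xi$-bundle. The subsheaf $\pi_*\Escr$ of $\pi_*\Ocal_Y \otimes W$ contains $(\pi_*\Ocal_Y \otimes W)(-B)$. It is therefore computed in split form by~\ref{sec-subsheaf} and~\ref{sec-fibers}.

\begin{lemma}
\label{lem-parabolic}
Let $A$ be the $k$-algebra of $G_c$-equivariant endomorphisms of $\Escr$. Let $\bar A \subset \End(W)$ be its image under restriction to the fiber at $P_{s_0}$. Then $\bar A$ is the full stabilizer of a flag $0=W_0 \subsetneq W_1 \subsetneq \cdots \subsetneq W_f=W$.
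\end{lemma}

\subsubsection{Proof}
The sheaf $\SEnd(\Escr)$ is a $1$-bundle. By~\ref{lem-descent} it equals $\pi^*\Ascr$ for a sheaf of algebras $\Ascr$ on $\po_k$ with $H^0(\Ascr)=A$. Since $\pi$ is faithfully flat, $\Ascr$ is an Azumaya algebra. The Brauer group of $\po_k$ equals that of the finite field $k$, which is zero. Hence $\Ascr \cong \SEnd(\Vscr)$ for some $\Vscr=\bigoplus_{i=1}^m\Ocal(a_i)$. A map $\Ocal(a_i) \to \Ocal(a_j)$ takes an arbitrary value at $s_0$ if $a_i \leq a_j$, and is zero otherwise. So the image of $A$ in $\End(\Vscr|_{s_0})$ is the stabilizer of a flag. Finally, the isomorphism $\End(\Vscr|_{s_0}) \cong \End(W)$ given by the rational point $P_{s_0}$ is induced by a linear isomorphism, by the Skolem-Noether theorem. \qed

\subsubsection{Proof of~\ref{prop-line}}
\label{sec-proof-line}
The algebra $A$ consists of the endomorphisms of the split bundle $\pi_*\Escr$ which commute with $\pi_*\Ocal_Y$ and $G_c$. So $A$ and $\bar A$ are computed by~\ref{sec-models}. The orthogonal complement of $\bar A$ under the trace form of $\End(W)$ is $\{u \mid uW_i \subset W_{i-1} \textnormal{ for all } i\}$. The common kernel of its elements is $W_1$, which is thereby computed.

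Choose $0 \neq v \in W_1$ and a linear form $\lambda$ on $W$ with $\lambda(v)=1$. The rank one projector $w \mapsto \lambda(w)v$ has image in $W_1$, so it lies in $\bar A$. Lift it to $a \in A$ by solving a linear system. The characteristic polynomial of $a$ on $\Escr$ has coefficients in $H^0(Y,\Ocal_Y)=k$. Evaluating at $P_{s_0}$ shows that it is $X^{m-1}(X-1)$. Hence $a^m$ is an idempotent of rank one. Its image $\Lscr$ is a $G_c$-stable direct summand of $\Escr$, so it is a $\xi$-line bundle. It is put in split form by~\ref{sec-subsheaf}. \qed

\section{Class field towers II: The algorithm}
\label{sec-algorithm}

\subsection{A linear obstruction}

\subsubsection{Allowing new ramification}
\label{sec-mu}
Let $B_0$ be the set of points of $B$ above which $\pi$ is unramified. Let $\widetilde Z$ be the $\FF_2$-vector space of pairs $\zeta=(\xi,T)$, where $\xi \in Z$ and $T \subset B_0$, subsets being added by symmetric difference.

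Given $\zeta$, let $\Lscr$ be a $\xi$-line bundle. By~\ref{lem-descent} there is an equivariant isomorphism $\mu:\Lscr^{2} \to \pi^*\Ocal(d)$, unique up to $k^{\times}$. Here $d=2\deg(\Lscr)/m$. The equivariant $\pi_*\Ocal_Y$-bilinear maps $\pi_*\Lscr \times \pi_*\Lscr \to (\pi_*\Ocal_Y)(d)$ form a line spanned by $\mu$, so $\mu$ is computed by~\ref{sec-models}. Put $d_T:=d+\deg T$ and
$$\mu_T:=\mu\cdot\prod_{b \in T}h_b:\Lscr^2 \longrightarrow \pi^*\Ocal(d_T).$$

\subsubsection{The obstruction map}
\label{sec-obstruction}
Fix homogeneous coordinates for each $s \in S$. They trivialize the fibers at $s$ of all the $\Ocal(j)$, compatibly with products. Let $\chi_s \in \{\pm1\}$ be the quadratic character of $\mu_T(u,u) \in k^{\times}$, where $u$ is any nonzero vector in the fiber of $\Lscr$ at $P_s$. Define
$$o(\zeta):=\big((-1)^{d_T},(\chi_s\chi_{s_0})_{s \in S}\big) \in \{\pm1\} \times \{\pm1\}^S.$$
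Tensoring $\Lscr$ with $\pi^*\Ocal(j)$ adds $2j$ to $d_T$ and leaves the $\chi_s$ unchanged. Rescaling $\mu$ multiplies all the $\chi_s$ by one sign. So $o(\zeta)$ depends only on $\zeta$. For a product of two elements of $\widetilde Z$ one may use the tensor product of their line bundles. The resulting map differs from the product of the two maps $\mu_T,\mu_{T'}$ by the square $\prod_{b \in T \cap T'}h_b^2$. Hence $o$ is a homomorphism.

\subsection{The double covers \texorpdfstring{$Y_{\zeta}$}{Y-zeta}}

\subsubsection{Construction}
\label{sec-double}
Let $\zeta \in \ker o$. Twist $\Lscr$ so that $d_T=0$, and rescale $\mu$ so that $\chi_{s_0}=1$. Then all $\chi_s=1$, and $\mu$ is determined up to a square in $k^{\times}$. Let
$$Y_{\zeta}:=\Spec_Y(\Ocal_Y \oplus \Lscr),$$
with multiplication given by $\mu_T$. The group $G_c$ acts on $Y_{\zeta}$ with quotient $\po_k$. Generically, $Y_{\zeta}$ is obtained by adjoining a square root of $\mu_T(u,u)$, where $u$ is now a nonzero rational section of $\Lscr$. Let $\kappa(\zeta)$ be the class of this function in $k(Y)^{\times}/k(Y)^{\times 2}$. As in~\ref{sec-obstruction}, the map $\kappa$ is a homomorphism on $\ker o$.

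\begin{lemma}
\label{lem-double}
\
\begin{enumerate}
\item \label{item-connected} For $\zeta \in \ker o$, one has $\kappa(\zeta) \neq 1$ if and only if $H^0(Y,\Lscr)=0$. In this case $Y_{\zeta}$ is a $(B,S)$-cover of degree $2m$ with group $G_c$.
\item \label{item-all} Every $(B,S)$-cover $Y'$ of degree $2m$ which dominates $Y$ is isomorphic to some $Y_{\zeta}$.
\end{enumerate}
\end{lemma}

\subsubsection{Proof}
The divisor of $\mu_T$ is $\pi^*T$, which is reduced and disjoint from $R$. So $Y_{\zeta}$ is smooth, and over $\po_k$ it is \'etale outside $B$ with ramification indices at most $2$. It is connected exactly when $\kappa(\zeta) \neq 1$. Since $\chi_s=1$, there are two rational points above each $P_s$. In particular $Y_{\zeta}$ is connected exactly when $H^0(Y_{\zeta},\Ocal)=k \oplus H^0(Y,\Lscr)$ equals $k$. In that case it is Galois with group $G_c$, and every $s \in S$ splits completely because it is unramified and has a rational preimage. This proves~\ref{item-connected}.

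For~\ref{item-all}, the Galois group of $Y'$ is a central extension of $G$ by a group of order $2$. Choosing a normalized set-theoretic section identifies it with some $G_c$. Let $\Ocal_Y \oplus \Lscr$ be the decomposition of the direct image of $\Ocal_{Y'}$ into eigensheaves of $z$. The branch locus of $Y' \to Y$ is $G$-stable. It is disjoint from $R$, since ramification indices over $\po_k$ are at most $2$. So it equals $\pi^{-1}(T)$ for some $T \subset B_0$.

Let $y \in R$. The points of $Y'$ above $y$ are permuted transitively by the central subgroup $\langle z \rangle$, so they have a common inertia group. Its generator $\tilde\tau_y$ has order $2$, lifts $\tau_y$ and acts trivially on the fiber of $Y'$ over $y$. Hence it acts trivially on the fiber of $\Lscr$ at $y$. These lifts define a marked cocycle $\xi$ for which $\Lscr$ is a $\xi$-line bundle. The multiplication $\Lscr^2 \to \Ocal_Y$ is equivariant with divisor $\pi^*T$, so it equals $\mu_T$ for some choice of $\mu$, and $d_T=0$. All $\chi_s=1$ because $S$ splits in $Y'$. Thus $\zeta=(\xi,T)$ lies in $\ker o$ and $Y' \cong Y_{\zeta}$. \qed

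\subsubsection{Proof of~\ref{th-algorithm}}
The algorithm has three steps.
\begin{enumerate}[label=(\arabic*)]
\item Compute a basis of $\widetilde Z$ by~\ref{sec-marked}. Evaluate $o$ on it, using~\ref{prop-line} and~\ref{sec-mu}.
\item Compute a basis of $\ker o$. For each of its elements $\zeta$, apply~\ref{prop-line} and~\ref{sec-mu} afresh, and normalize $(\Lscr,\mu)$ as in~\ref{sec-double}.
\item If one of these line bundles has $H^0(Y,\Lscr)=0$, output the split bundle $\pi_*\Ocal_Y \oplus \pi_*\Lscr$ with its multiplication and its $G_c$-action. Otherwise report that $k(Y)=\Omega(B,S)$.
\end{enumerate}
Since $\dim\widetilde Z \leq m^2+mn+n$ and $|S| \leq q+1$, the running time is polynomial. An output in step (3) is a model of a $(B,S)$-cover of degree $2m$ by~\ref{lem-double}\ref{item-connected}.

Suppose that $k(Y) \neq \Omega(B,S)$. Then $Y$ is properly dominated by a $(B,S)$-cover with group $G''$. The kernel of $G'' \to G$ is a nontrivial normal subgroup of a finite $2$-group, so it has a subgroup of index $2$ which is normal in $G''$. This gives a $(B,S)$-cover of degree $2m$ dominating $Y$. By~\ref{lem-double}\ref{item-all}, the homomorphism $\kappa$ is nontrivial. It is therefore nontrivial on some element of the basis of step (2), and the algorithm outputs a model.

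For the last assertion, start from $Y_0=\po_k$ and iterate. By~\ref{sec-models}, the size of the input at each stage is polynomial in the degree at that stage. \qed

\section{Class field towers III: Many split points}
\label{sec-GS}
In this section $B$ consists of $n=r+1$ rational points $b_1,\ldots,b_n$, with $r \geq 4$.

\subsection{Presentations}

\subsubsection{The arithmetic group}
\label{sec-presentation}
Let $M$ be the maximal pro-$2$ extension of $\bar k(\po)$ which is unramified outside $B$ and has ramification indices at most $2$. By Grothendieck's description of the tame fundamental group \cite[XIII, Cor.~2.12]{SGA1}, its Galois group is the pro-$2$ group
$$\Delta=\langle x_1,\ldots,x_n \mid x_1^2=\cdots=x_n^2=x_1\cdots x_n=1\rangle,$$
where $x_i$ generates an inertia group above $b_i$. Let $\Pi=\Gal(M/k(\po))$. For every rational point $s \notin B$, choose a Frobenius element $\varphi_s \in \Pi$ above $s$. For each such $s$, the group $\Pi$ is the semidirect product of $\Delta$ and the closed subgroup generated by $\varphi_s$. The group $\Gamma(B,S)$ is the quotient of $\Pi$ by the closed normal subgroup generated by the $\varphi_s$ with $s \in S$.

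Since $b_i$ is rational and $x_i^2=1$, one has $\varphi_{s_0}x_i\varphi_{s_0}^{-1}=w_ix_iw_i^{-1}$ for some $w_i \in \Delta$. The elements $x_1,\ldots,x_r$ generate $\Delta$. Hence
$$\Gamma(B,\{s_0\})=\big\langle x_1,\ldots,x_r \ \big|\ (x_1\cdots x_r)^2=1,\ x_i^2=[w_i,x_i]=1 \textnormal{ for } 1 \leq i \leq r\big\rangle.$$
This is a presentation with $r$ generators and $2r+1$ relations, all in $D_2F_r$.

\subsubsection{Example: Small fields}
Let $q \geq 37$, let $n=25$ and let $S$ be any set of $11$ further rational points. Then $\Gamma(B,S)$ is obtained from $\Gamma(B,\{s_0\})$ by imposing $10$ relations. Suppose that they span a space of dimension $j \leq 10$ in the Frattini quotient. Eliminating $j$ generators gives a presentation with $24-j$ generators and $59-j$ relations, all in the Frattini subgroup. At $t=1/7$ the polynomial in~\ref{th-vinberg} takes the value $6(j-10)/49 \leq 0$. So~\ref{th-algorithm} computes an infinite tower over $\FF_q$ with $1/\gamma=44/21$.

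\begin{lemma}
\label{lem-pigeonhole}
Let $l \geq 3$ and $N \geq 1$ be integers. Assume that
$$1-rt+(2r+1)t^2+(N-1)t^l \leq 0 \textnormal{ for some } t \in (0,1), \quad \textnormal{ and } \quad q-r>(N-1)2^{e_l(r+1)}.$$
Then there is a set $S$ of $N$ rational points outside $B$ such that $\Gamma(B,S)$ is infinite.
\end{lemma}

\subsubsection{Proof}
The maximal pro-$2$ quotient $\Pi'$ of $\Pi$ has $r+1$ generators, so $|\Pi'/D_l\Pi'| \leq 2^{e_l(r+1)}$. There are $q-r$ rational points outside $B$. Hence there is a set $S$ of $N$ of them whose elements $\varphi_s$ have the same image in $\Pi'/D_l\Pi'$. Choose $s_0 \in S$. The group $\Gamma(B,\{s_0\})$ is a quotient of $\Pi'$ in which $\varphi_{s_0}=1$. So the images of the other $N-1$ elements $\varphi_s$ lie in $D_l\Gamma(B,\{s_0\})$, and they lift to $D_lF_r$ by~\ref{sec-zassenhaus}. Adding these lifts to the relations of~\ref{sec-presentation} gives a presentation of $\Gamma(B,S)$. Now apply~\ref{th-vinberg}. \qed

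\subsection{Choice of parameters}

\subsubsection{Proof of~\ref{prop-pairs}}
Fix $l \geq 3$. Let $r$ be the largest integer such that $r^l2^{e_l(r+1)} \leq q$. Put
$$t=\frac{l}{(l-1)r}, \qquad N=\Big\lceil t^{-l}\Big(\frac{1}{l-1}-(2r+1)t^2\Big)\Big\rceil.$$
For large $q$ one has $0<t<1$ and $1 \leq N \leq r^l$. The first hypothesis of~\ref{lem-pigeonhole} holds because $rt-1=1/(l-1)$. The second holds because $2^{e_l(r+1)}>r$. We obtain a pair with $\Gamma(B,S)$ infinite and $1/\gamma(B,S)=4N/(r-3)$. As $q \to \infty$,
$$N \sim \frac{(l-1)^{l-1}}{l^l}\,r^l, \qquad \log_2q \sim \frac{r^{l-1}}{l-1}, \qquad \textnormal{so} \qquad \frac{1}{\gamma(B,S)} \sim 4\Big(1-\frac1l\Big)^l\log_2q.$$
Since $l$ is arbitrary, the first assertion follows.

Now let $q>2^{3600}$ and $l=3$. One has $e_3(83)=3569$ and $82^3<2^{20}$, so $r \geq 82$. Then $0<t<1$, and
$$N=\Big\lceil \tfrac{4}{27}\big(r^3-9r^2-\tfrac92r\big)\Big\rceil$$
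lies between $1$ and $r^3$. So the construction applies. Dividing by $r-3$, and using the maximality of $r$, gives
$$\frac{1}{\gamma(B,S)}>\frac{16}{27}(r^2-6r-24) \quad \textnormal{ and } \quad \log_2q+1<\frac{(r+2)(r+5)}{2}+3\log_2(r+1)+1.$$
At $r=82$ the first right-hand side exceeds $3678$ and the second is less than $3675$. Their difference increases with $r$ for $r \geq 82$. Hence $1/\gamma(B,S)>\log_2q+1$. Finally $\log_2(2-1/q) \geq 1-1/q$ by concavity, so
$$\frac{1}{\log_q(2-1/q)} \leq \frac{q}{q-1}\log_2q<\log_2q+1.$$
This proves~\eqref{eq-GV}. \qed

\section{Codes: Construction \texorpdfstring{\&}{and} decoding}
\label{sec-codes}
Keep the notation of~\ref{th-codes}. Let $Y=Y_j$ be the curve of degree $m=2^j$ computed by~\ref{th-algorithm}, let $g$ be its genus and let $D=\pi^{-1}(S)$. By~\ref{lem-numerics}, $D$ consists of $\nu$ rational points and $g-1 \leq \gamma\nu$. The genus is read off from the model, since $1-g=\sum_i(1-d_i)$.

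\subsection{Construction}

\subsubsection{Line bundles of arbitrary degree}
\label{sec-sections}
We only use line bundles $\pi^*\Ocal(i)(-F)$, where $F$ is an effective divisor supported on $D$, and where $i$ and $\deg F$ are $O(\nu)$. Every degree $a \geq 0$ occurs: Take $i=\lceil a/m\rceil$ and let $F$ consist of $im-a$ points above $s_0$. The sections of such a bundle form the subspace of $H^0(\po_k,(\pi_*\Ocal_Y)(i))$ cut out by vanishing conditions at points of $D$. By~\ref{sec-fibers}, this subspace and its restriction map to the fibers at $D$ are computed in time polynomial in $\nu$. Products of sections are given by the model.

\subsubsection{Proof of~\ref{th-codes}\ref{item-parameters}-\ref{item-construct}}
Let $\Mscr$ be a line bundle as in~\ref{sec-sections} of degree $a=\lfloor(1-\delta)\nu\rfloor$. The code is the image of
$$H^0(Y,\Mscr) \longrightarrow H^0(D,\Mscr|_D) \cong k^{\nu}.$$
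A nonzero section has at most $a<\nu$ zeros. So the map is injective, and the minimum distance is at least $d:=\nu-a \geq \delta\nu$. By Riemann-Roch, the dimension is at least $a+1-g \geq (1-\delta-\gamma)\nu-1$. A generator matrix is computed by~\ref{sec-sections}. \qed

\subsection{Decoding, d'apr\`es Ehrhard}
Assume that $\gamma \leq 1/5$. Discarding finitely many $j$, assume also that $\nu \geq 20$. Then $\nu \geq 4g$.

\subsubsection{The bundle of a received word}
Let $w \in H^0(D,\Mscr|_D)$ be the received word. It determines the rank two bundle
$$\Vscr:=\{(u,v) \in \Ocal_Y \oplus \Mscr \mid v|_D=u|_D\cdot w\}$$
of degree $-d$. For every $\Nscr$ as in~\ref{sec-sections}, the space $H^0(\Vscr \otimes \Nscr)$ is computed from $w$ by linear algebra. Put $t=\lfloor(d-1)/2\rfloor$. Suppose that $w$ differs from the restriction of $f \in H^0(Y,\Mscr)$ exactly on a subset $E \subset D$ with $|E| \leq t$. The maps $u \mapsto (u,uf)$ and $(u,v) \mapsto v-uf$ give an exact sequence
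$$0 \longrightarrow \Ocal_Y(-E) \longrightarrow \Vscr \longrightarrow \Mscr(E-D) \longrightarrow 0.$$
Define the \underline{excess} of $\Nscr$ to be $h^0(\Vscr \otimes \Nscr)-h^0(\Nscr(-E))$. It is non-negative.

\subsubsection{Proof of~\ref{th-codes}\ref{item-decode}}
Start with a line bundle $\Nscr$ of degree $t+2g$. As long as some $P \in D$ satisfies
$$h^0(\Vscr \otimes \Nscr(-P))=h^0(\Vscr \otimes \Nscr)-2,$$
replace $\Nscr$ by $\Nscr(-P)$. When there is no such $P$, take a nonzero $(u,v) \in H^0(\Vscr \otimes \Nscr)$ and solve the linear equation $v=uf'$ for $f' \in H^0(Y,\Mscr)$. We claim that $f'=f$ is its unique solution.

Initially $\Nscr \otimes \Mscr(E-D)$ has degree at most $2t+2g-d \leq 2g-1$, so the excess is at most $g$. Each replacement lowers $h^0(\Nscr(-E))$ by at most one, so it lowers the excess by at least one. Hence there are at most $g$ replacements. At the end $\Nscr(-E)$ has degree at least $g$, so it has a nonzero section, and so does $\Vscr \otimes \Nscr$.

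Suppose that the final excess is positive. Then $\Vscr \otimes \Nscr$ has a nonzero section in the subbundle $\Nscr(-E)$ and a section outside it. Their wedge product is a nonzero section of a line bundle of degree at most $2(t+2g)-d \leq 4g-1<\nu$. So the two sections are independent at some $P \in D$, and one more replacement is possible. This is a contradiction. Hence the final excess is zero, and every nonzero section is of the form $(u,uf)$ with $u \neq 0$. This proves the claim. Since $d \geq \delta\nu$, all patterns of fewer than $\delta\nu/2$ errors are corrected. \qed

\subsection{Prime fields}

\subsubsection{Proof of~\ref{cor-main}}
By~\ref{prop-pairs} there is a pair $(B,S)$ over $\FF_p$ with $\Gamma(B,S)$ infinite and $\gamma<\log_p(2-1/p)<1/5$. For $\delta=(p-1)/(2p-1)$ one has $1-\delta-\gamma>1-H_p(\delta)$ by \S\ref{sec-intro-GV}. Choose $\rho$ strictly between these two numbers and apply~\ref{th-codes} for all large $j$.

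For the last assertion, $H_p(\delta)-\delta=(H_2(\delta)+o(1))/\log_2p$ uniformly in $\delta$ as $p \to \infty$. By~\ref{prop-pairs} one may take $\gamma \leq (e/4+o(1))/\log_2p$. It remains to note that $H_2(\delta)>0.72>e/4$ on $[1/5,4/5]$. \qed

\end{document}
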